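\documentclass[11pt]{amsart}
\usepackage{amssymb}
\usepackage[margin=1.1in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem*{restated}{Theorem \ref{thm:main}}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\N}{\mathbb{N}}
\newcommand{\Cantor}{2^{\N}}
\newcommand{\TT}{\mathcal{T}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\res}{\mathord{\upharpoonright}}
\newcommand{\dg}[1]{\mathbf{#1}}
\newcommand{\bb}{\mathfrak{b}}
\newcommand{\cc}{\mathfrak{c}}
\newcommand{\leT}{\le_{\mathrm T}}

\title{Strong minimal covers in the Turing degrees}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Spector asked which Turing degrees have a strong minimal cover. We show that there is no Borel characterization: the property is complete analytic, even for hyperimmune-free minimal degrees. More precisely, to every tree on $\N$ we continuously assign a minimal degree whose strong minimal covers correspond bijectively to the infinite paths of the tree. It follows that a Turing degree can have any prescribed finite number of strong minimal covers, that some arithmetical degree has a strong minimal cover but no hyperarithmetical one, and that the cupping property is complete coanalytic.
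\end{abstract}

\maketitle

\section{Introduction}

Let $\dg a<\dg b$ be Turing degrees. If no degree lies strictly between them, $\dg b$ is called a \emph{minimal cover} of $\dg a$. If the degrees strictly below $\dg b$ are exactly the degrees $\le\dg a$, it is called a \emph{strong minimal cover} of $\dg a$. At the opposite extreme, $\dg a$ has the \emph{cupping property} if every $\dg b>\dg a$ equals $\dg a\vee\dg c$ for some $\dg c<\dg b$. Such a degree has no strong minimal cover.

By Spector's construction \cite{Spe56}, every degree has continuum many minimal covers. Deciding which degrees have a strong minimal cover is known as Spector's problem. For the Weihrauch degrees, the corresponding problem was solved by Lempp, Miller, Pauly, Soskova, and Valenti \cite{LMPSV}, who listed all the strong minimal covers explicitly. We prove that no comparable description exists for the Turing degrees, by determining the exact complexity of the problem. The proof lets us prescribe all the strong minimal covers of a degree at once.

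\subsection{Background}

Work on Spector's problem has produced sufficient conditions on both sides. A degree has a strong minimal cover if it is c.e.\ traceable (Ishmukhametov \cite{Ish99}), if it is hyperimmune-free and not fixed-point-free (Lewis \cite{Lew07}), or if it is $2$-random (Barmpalias and Lewis \cite{BL12}). It has the cupping property if it is array noncomputable (Downey, Jockusch, and Stob \cite{DJS96}) or a PA degree (Ku\v{c}era; see \cite[Section 3]{Lew07}). These results settle the problem for the c.e.\ degrees: such a degree has a strong minimal cover iff it is c.e.\ traceable \cite{Ish99}. Yates asked whether being minimal is also a sufficient condition; see \cite{Lew07}. Each of the conditions just mentioned defines a Borel set of reals.

The closest earlier work to ours is \cite{Lew07}. There, the cupping property for $A$ is derived from an $A$-computable perfect tree none of whose paths computes $A$, and such trees are found by a coloring argument inside a much wider tree. We start from the same idea.

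Recall that a degree is \emph{hyperimmune-free} if every function it computes is dominated by a computable function. We use the following standard results.
\begin{itemize}
\item[(F1)] If $Y$ has hyperimmune-free degree and $B\leT Y$, then $B=\Phi(Y)$ for a functional $\Phi$ that is total on every oracle \cite{Joc69}.
\item[(F2)] If $A\leT Y$ and $Y$ computes a function dominated by no $A$-computable function, then $Y\equiv_{\mathrm T}A\oplus Z$ for some $Z\in\Cantor$ that lies in no nowhere dense $\Pi^0_1(A)$ class. This is the relativization of Kurtz's theorem that hyperimmune degrees contain weakly $1$-generic sets \cite{Kur83}.
\item[(F3)] The set of trees $S\subseteq\N^{<\N}$ whose set $[S]$ of infinite paths is nonempty is complete analytic \cite[27.1]{Kec95}.
\end{itemize}
We also use effective compactness freely. In particular, the inclusion of a $\Pi^0_1$ class in an effectively open set is a c.e.\ relation. If a $\{0,1\}$-valued functional is total on a $\Pi^0_1$ class, then its image is uniformly a $\Pi^0_1$ class. If it is moreover constant there, its value is computable, and if it is injective there, its inverse is computable.

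\subsection{Our main theorems}

The first main theorem turns an arbitrary tree into a degree.

\begin{theorem}\label{thm:main}
There is a continuous map $S\mapsto A_S$ from trees on $\N$ to $\Cantor$ such that the degree $\dg a_S$ of $A_S$ has the following properties.
\begin{enumerate}
\item $\dg a_S$ is minimal and hyperimmune-free.
\item There is a bijection $f\mapsto\dg b_f$ from $[S]$ onto the strong minimal covers of $\dg a_S$.
\item Every other degree $\dg b>\dg a_S$ equals $\dg a_S\vee\dg c$ for some $\dg c<\dg b$.
\item $A_S$ is arithmetical in $S$, and $f$ is arithmetical in $S\oplus Y$ for every $Y\in\dg b_f$.
\end{enumerate}
\end{theorem}

The second main theorem is our answer to Spector's problem. It rules out any characterization by traceability, domination, randomness, jump classes, or other Borel properties.

\begin{theorem}\label{thm:complete}
The set of reals whose degree has a strong minimal cover is complete analytic. The set of reals whose degree has the cupping property is complete coanalytic. No Borel set separates these two sets, even within the reals of hyperimmune-free minimal degree.
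\end{theorem}

\begin{proof}
Quantifiers over the degrees below a given real can be replaced by number quantifiers. Hence the first set is $\Sigma^1_1$ and the second is $\Pi^1_1$. By Theorem~\ref{thm:main}, $A_S$ belongs to the first set if $[S]\ne\emptyset$, and to the second if $[S]=\emptyset$. Now apply (F3).
\end{proof}

A Weihrauch degree has at most one strong minimal cover, while the number of its minimal covers can be any cardinal up to $2^{\aleph_0}$ \cite{LMPSV}. In the Turing degrees, it is the number of strong minimal covers that varies.

\begin{corollary}
Let $\kappa$ be a cardinal. The following are equivalent:
\begin{enumerate}
\item Some Turing degree has exactly $\kappa$ strong minimal covers.
\item Some minimal degree has exactly $\kappa$ strong minimal covers.
\item $\kappa\le\aleph_0$ or $\kappa=2^{\aleph_0}$.
\end{enumerate}
\end{corollary}

\begin{proof}
The reals whose degree is a strong minimal cover of a fixed degree form a Borel set, which is countable or of size continuum. This gives $(1)\Rightarrow(3)$. For $(3)\Rightarrow(2)$, apply Theorem~\ref{thm:main} to a tree with $\kappa$ paths.
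\end{proof}

Thus some degree has a unique strong minimal cover. The case $\kappa=0$ shows that the answer to Yates's question is negative. Finally, the strong minimal covers of a simply defined degree can all be hard to find.

\begin{corollary}
There is an arithmetical minimal degree that has a strong minimal cover, but no hyperarithmetical one.
\end{corollary}

\begin{proof}
Apply Theorem~\ref{thm:main} to Kleene's computable tree that has infinite paths but no hyperarithmetical path.
\end{proof}

\section{Proof of the main theorems}

It remains to prove Theorem~\ref{thm:main}. The real $A_S$ will be a perfect tree $T$. Every degree above $T$ is the join of $T$ with one of its paths, and it can be a strong minimal cover only if all such paths compute $T$. So we need to control exactly which paths compute $T$.

The intended strong minimal covers have the form $T\oplus B$, where $B$ ranges over a $\Pi^0_1(T)$ class $Q_T$. Each $\tau\in S$ receives a part of $Q_T$, on which we meet the $|\tau|$-th requirement for being a strong minimal cover. The cost is that a nowhere dense set of paths may have to compute $T$. We arrange that no other paths compute $T$, apart from $T$-computable ones. A strong minimal cover must then make use of infinitely many $\tau$, and the choice of $Q_T$ ensures that these lie on one path of $S$.

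We build $T$ by forcing. The use of c.e.\ sets of bad strings and of their closures comes from bushy tree forcing \cite{KL09,KM17}, which was applied to strong minimal covers in \cite{CGM16}. The use of norms comes from creature forcing \cite{RS99}. The main new steps are Lemmas~\ref{lem:phases} and~\ref{lem:hidden}.

\subsection{The space of trees and the class $Q$}

Fix an increasing computable function $\Lambda$ with $\Lambda(x)>x$ that eventually dominates every primitive recursive function. We write $\Lambda^l$ for its $l$-th iterate, and define numbers $a_l$ and $D_l$ by recursion.

A \emph{node} of level $l$ is a string $v$ of length $l$ with $v(j)<a_j$ for all $j<l$. A \emph{history} of height $l$ is a nonempty set of nodes of level $\le l$, closed under initial segments, in which every node of level $<l$ has exactly two immediate successors. Its nodes of level $l$ are its \emph{leaves}. Let $D_l$ be the sum of $l$, the number of nodes of level $l$, and the number of histories of height $l$. Let $a_l=2^{\Lambda^l(D_l)}$.

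Let $\TT$ be the space of unions of increasing sequences of histories, one of each height. We identify $T\in\TT$ with its characteristic function, and we say that $T$ \emph{passes through} each of its histories. For $Z\in\Cantor$, let $P_T(Z)$ be the path of $T$ that turns left or right at level $l$ according to $Z(l)$. Then $P_T$ is a homeomorphism onto the set of paths of $T$, and $T\oplus P_T(Z)\equiv_{\mathrm T}T\oplus Z$.

For $C\subseteq\TT\times\Cantor$, let $C_T$ be the fiber of $C$ over $T$, and let
\[
C|r=\{(T,B): B\res r=B'\res r\text{ for some }B'\in C_T\}.
\]
The next lemma combines a thin class construction, as in \cite{MPE70,JS72}, with restraints of the kind used for strong jump traceability \cite{FNS08}.

\begin{lemma}\label{lem:Q}
There is a $\Pi^0_1$ class $Q\subseteq\TT\times\Cantor$ with the following properties.
\begin{itemize}
\item[(Q1)] Every $Q_T$ is nonempty and perfect, and every $Q|r$ is clopen. We write $\xi(r)$ for the canonical code of $Q|r$. We have $\xi\leT\emptyset'$.
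\item[(Q2)] Let $\OO$ be a c.e.\ family of clopen sets. If for every $r$ some $O\in\OO$ satisfies $(Q\cap O)|r=Q|r$, then $Q\subseteq O$ for some $O\in\OO$.
\item[(Q3)] Let $V$ be c.e.\ in $\xi$ and let $(I_n)$ be a computable sequence of finite sets. There are uniformly c.e.\ sets $V_{n,j}$ such that, for almost all $n$, $V\cap I_n=V_{n,j}$ for some $j\le n$.
\end{itemize}
\end{lemma}

\begin{proof}
We build a decreasing computable sequence of clopen sets $Q_t$, starting with the whole space, and let $Q=\bigcap_tQ_t$. Let $\xi_t(r)$ be the code of $Q_t|r$. List the c.e.\ families of clopen sets as $\OO_i$. Let $e$ range over the pairs consisting of a c.e.\ operator $V_e$ and a partial computable sequence $(I_{e,n})_n$ of finite sets.

We keep markers $r_0<r_1<\cdots$, initially $r_i=i+1$. To \emph{reset from $i$} is to add one large number to each of $r_i,r_{i+1},\dots$, so that $r_i$ exceeds all uses seen so far and the current clopen set depends only on the first $r_i-1$ bits of $B$. Stage $t$ has two steps.

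First, look for the least $i\le t$ that has not yet acted and for which some $O$ enumerated in $\OO_i$ by stage $t$ satisfies $(Q_t\cap O)|r_i=Q_t|r_i$. If there is one, then $i$ \emph{acts}: let $Q_{t+1}=Q_t\cap O$ and reset from $i+1$. Otherwise let $Q_{t+1}=Q_t$.

Second, consider each $e\le n\le t$ for which $I_{e,n}$ has been computed. Let $j$ be the number of $i<n$ that have acted. Put into $V_{e,n,j}$ every element of $I_{e,n}$ that $V_e$ enumerates in $t$ steps with oracle $\xi_{t+1}$. If this adds a new element, reset from $n$.

Each marker moves finitely often. After $r_i$ reaches its final value, no $i'<i$ acts, so $Q_t|r_i$ is constant. By compactness it equals $Q|r_i$. Hence $Q|r_i$ is clopen and does not depend on the bit $B(r_i-1)$. No action empties a fiber, so (Q1) follows.

Suppose $\OO_i$ satisfies the hypothesis of (Q2), and choose $O$ for the final value of $r_i$. Then $(Q_t\cap O)|r_i=Q_t|r_i$ for all large $t$, so $i$ acts at some stage. This gives (Q2).

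For (Q3), let $n\ge e$ and consider the final value of $j$. Every computation that puts an element into $V_{e,n,j}$ is preserved by the reset, and every true computation is eventually seen. Thus $V_{e,n,j}=V_e^\xi\cap I_{e,n}$.
\end{proof}

A \emph{piece} is a clopen set $R\subseteq\TT\times\Cantor$ such that $(Q\cap R)_T\neq\emptyset$ for every $T$. By (Q1), the projection to $\TT$ of the intersection of $Q$ with a clopen set is clopen, and it can be found using $\xi$. So being a piece is decidable in $\xi$. Also, every piece $R$ has a subpiece that is \emph{$l$-narrow}, meaning that on it $B\res l$ is a locally constant function of $T$. To get one, take over $T$ the leftmost string of length $l$ with an extension in $(Q\cap R)_T$.

\begin{lemma}\label{lem:select}
Let $R_1,\dots,R_k$ be pieces and let $U\subseteq\TT\times(\Cantor)^k$ be open. Let $W$ be the set of $T$ such that $(T,B_1,\dots,B_k)\in U$ for some $B_j\in(Q\cap R_j)_T$. Then $W$ is open, and it is $\xi$-effectively open if $U$ is. For every closed $C\subseteq W$ there are subpieces $R'_j\subseteq R_j$ such that $(T,B_1,\dots,B_k)\in U$ whenever $T\in C$ and $B_j\in(R'_j)_T$ for all $j$.
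\end{lemma}

\begin{proof}
By (Q1), $T\in W$ iff there are a history $h$ of $T$ and strings $\beta_j$ such that everything extending $(h,\beta_1,\dots,\beta_k)$ is in $U$, and everything extending $(h,\beta_j)$ is in $R_j\cap(Q|r_j)$, where $r_j=|\beta_j|$. This gives the first assertion. For the second, cover $C$ by finitely many such histories, all of the same height. Over each of them let $R'_j$ be the cylinder given by $\beta_j$, and elsewhere let it agree with $R_j$.
\end{proof}

In particular, since the fibers of $Q$ are perfect, every piece has two, and hence infinitely many, pairwise disjoint subpieces. We will use (Q2) in the following form.

\begin{lemma}\label{lem:generic}
Let $R$ be a piece and let $\OO$ be a c.e.\ family of clopen subsets of $R$. Suppose that any finitely many subpieces $R_j$ of $R$ have subpieces $R'_j\subseteq R_j$ with $\bigcup_jR'_j\in\OO$. Then $Q\cap O=Q\cap R$ for some $O\in\OO$.
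\end{lemma}

\begin{proof}
Fix $r$. For each binary string $\beta$ of length $r$, define a subpiece $R_\beta$ of $R$ as follows. If $\beta$ has an extension in $(Q\cap R)_T$, restrict $R_T$ to the extensions of $\beta$. Otherwise leave $R_T$ unchanged. For any subpieces $R'_\beta\subseteq R_\beta$, the set $O'=R^c\cup\bigcup_\beta R'_\beta$ satisfies $(Q\cap O')|r=Q|r$. So (Q2) applies to $\{R^c\cup O:O\in\OO\}$.
\end{proof}

\begin{corollary}\label{cor:tt}
If $\Phi$ is total on $\TT\times\Cantor$ and $B,B'\in Q_T$ are distinct, then $\Phi(T,B)\neq B'$.
\end{corollary}

\begin{proof}
Fix $l$. Let $\OO$ be the c.e.\ family of clopen $O$ such that $\Phi(T,B)\ne B'$ whenever $B,B'\in(Q\cap O)_T$ and $B\res l\ne B'\res l$. Given pieces $R_j$, first make them $l$-narrow. For every $T$ and all $i\ne j$, the condition $\Phi(T,B_i)\ne B_j$ is open and dense in the product of the perfect sets $(Q\cap R_j)_T$. Hence Lemma~\ref{lem:select} gives subpieces whose union is in $\OO$. By Lemma~\ref{lem:generic}, the whole space is in $\OO$.
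\end{proof}

\subsection{The forcing conditions}

A \emph{norm} on a finite set is a monotone map from its subsets to $\N$ such that $\|\emptyset\|=0$ and
\[
\|X\cup Y\|\le\max(\|X\|,\|Y\|)+1 .
\]
Sets of norm $0$ are \emph{null}. A union of $k$ null sets has norm at most $k$. If $\|X\cup Y\|>k>\|Y\|$, then $\|X\|\ge k$. To \emph{lower} a norm by $k$ is to replace it by $\max(\|\cdot\|-k,0)$, which is again a norm.

If singletons are null and the whole set has norm $>m+k$, where $m\geq1$, then there are $k$ pairwise disjoint sets of norm $\ge m$. Indeed, a minimal set of norm $\ge m$ has norm exactly $m$, so we can remove $k$ such sets one after another.

\begin{definition}
A \emph{block} from level $l$ to level $l'>l$ consists of finitely many \emph{slots} and \emph{situations}, with the following data.
\begin{itemize}
\item A slot $x$ sits at a node of level $l$. It carries a norm $\nu_x$ on the nodes of level $l'$ above that node, for which singletons are null.
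\item A situation $s$ has a history $h_s$ of height $l$, each leaf of which is declared either \emph{free} or \emph{bound}. It \emph{uses} one slot at each free leaf. It carries a set $F_s$ of histories of height $l'$ extending $h_s$, and a norm $w_s$ on $F_s$.
\end{itemize}
A \emph{box} $G$ for $s$ is a choice of a non-null set $G_x$ for each slot $x$ used by $s$. Let $F_s[G]$ consist of the members of $F_s$ whose leaves above each such $x$ all lie in $G_x$. The \emph{quality} of the block is the least of the numbers $w_s(F_s[G])$ and of the $\nu_x$-norms of the whole sets.

A block is \emph{plain} if its slots are just the nodes of level $l$, and its situations are just distinct histories.
\end{definition}

Thus, above the free leaves we can steer the tree into any non-null sets, independently of one another. Nothing of the kind is promised above a bound leaf. Blocks that are not plain appear only in Section~\ref{sec:split}.

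\begin{definition}
A \emph{condition} $p$ consists of a computable sequence of plain blocks and a c.e.\ set of \emph{bad} histories. The $n$-th block goes from level $l_n$ to level $l_{n+1}$, and its set of situations is $H_n$. The set $H_0$ has one element, the \emph{stem}, and $H_{n+1}=\bigcup_{h\in H_n}F_h$. The members of $F_h$ are the \emph{successors} of $h$. Histories that are not bad are \emph{good}. We require:
\begin{enumerate}
\item The stem has a free leaf. Every leaf of a successor of $h$ that lies above a free leaf of $h$ is free.
\item The stem is good. Successors of bad histories are bad. The bad successors of a good history $h$ form a $w_h$-null set.
\item Every block has quality $\ge1$. There is a constant $c$ such that, for almost all $n$, the $n$-th block has quality $\ge\Lambda^{l_n-c}(D_{l_n})$.
\end{enumerate}
The \emph{quality} of $p$ is the least quality of its blocks. Let $[p]$ be the $\Pi^0_1$ class of trees that pass through a good member of every $H_n$. A condition $q$ \emph{extends} $p$ if $[q]\subseteq[p]$ and every history of $q$ is a history of $p$ with the same free leaves.
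\end{definition}

There is a condition $p_0$ with $l_n=n$ in which all histories occur, all leaves are free, and nothing is bad. For nonempty $G$ and $X$, take $\nu_v(G)=\lceil\log_2|G|\rceil$ and $w_h(X)=\Lambda^n(D_n)$.

Every good history has a good successor, so $[p]\neq\emptyset$. We can \emph{move the stem} to any good history by discarding everything that does not extend it. If an open set meets $[p]$, then moving the stem puts $[p]$ inside it.

We fix $c$ for each condition and, when $l_n>c$, put $\theta_n=\Lambda^{l_n-c-1}(D_{l_n})\ge D_{l_n}$. By the choice of $\Lambda$:
\begin{equation}\label{eq:growth}
\parbox{0.82\textwidth}{for every primitive recursive $g$ and almost all $n$, all blocks of $p$ from the $n$-th on have quality at least $g(\theta_n)$.}
\end{equation}

We need three operations on blocks.

\emph{Prolonging.} Suppose that each $h_s$ in a block is a history of $p$ with the same free leaves, and that each $F_s\subseteq H_m$. We prolong the block to level $l_{m+1}$ by replacing $F_s$ with $\bigcup_{h\in F_s}F_h$ and defining, for $k\ge1$,
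\begin{equation}\label{eq:compose}
\begin{aligned}
\nu_x(G)\ge k&\iff\nu_x\{u:\nu_u(G)\ge k\}\ge k,\\
w_s(X)\ge k&\iff w_s\{h:w_h(X)\ge k\}\ge k .
\end{aligned}
\end{equation}
Here and below, a norm is applied to the part of a set that lies in its domain. The new maps are norms: if $X\cup Y$ has norm $\ge k+1$, sort the witnesses $h$ according to which of $X,Y$ has $w_h$-norm $\ge k$. Singletons of nodes remain null.

The new quality is at least the smaller of the two old qualities. Indeed, a new box $G$ gives an old box formed by the sets $\{u:\nu_u(G)\ge1\}$. For every history in that box, $G$ gives a box in the $m$-th block, by requirement (1), if we impose no restriction at its other free leaves.

Prolonging the blocks of $p$ itself defines $\nu_u(G)$ and $w_h(X)$ whenever $u,h$ are at a level $l_m$ and $G,X$ are at a level $l_{m'}\ge l_m$. When $m'=m$, the value is $\infty$ for a set containing $u$ (or $h$), and $0$ otherwise. The equivalences \eqref{eq:compose} then hold at every intermediate level $l_{m''}$. By induction, the bad histories of any given height form a null set above each good history.

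\emph{Refining.} A \emph{block over $p$ at $n$} is a block from $l_n$ to some $l_m$ with the following properties. Each $h_s$ is in $H_n$ with the same free leaves, and $F_s\subseteq H_m$. Every set that is null in $p$ above $h_s$ is $w_s$-null, and every set that is null in $p$ above the node of a slot $x$ is $\nu_x$-null. If the block is plain and its set of situations is $H_n$, we call it a \emph{refinement of $p$ at $n$}. A tree \emph{passes through} a block if it passes through a member of some $F_s$.

Suppose we are given a computable sequence, finite or infinite, of refinements of $p$ on non-overlapping intervals of levels, where a refinement at $n$ has quality $\ge\theta_n$. We can \emph{insert} them in place of the corresponding blocks of $p$, and discard the histories that are no longer reached. The result is an extension of $p$ with the same stem, in which a history is bad iff it is bad in $p$.

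If $\bb$ and $\bb'$ are blocks over $p$ with the same slots and situations, we say that $\bb'$ \emph{refines} $\bb$ if, after $\bb$ is prolonged to end at the same level, $\bb'$ has smaller sets $F_s$ and more null sets (in the weak sense). This relation is transitive.

\emph{Lifting.} Let $\bb$ be a block over $p$ at $n$ of quality $\geq1$, and let $s$ be a situation with $h_s$ good. The data of $s$ and of its slots, followed by the later blocks of $p$, form an extension $p_s$ of $p$ with stem $h_s$. (The other nodes of level $l_n$ keep their norms from $p$.)

A refinement $\cc$ of $p_s$ at $0$ \emph{lifts} to a refinement of $\bb$: prolong $\bb$, and replace the data of $s$ and of its slots by those of $\cc$. This creates no new boxes for the other situations. So the lift has quality $\ge\Theta$ provided that $\bb$, $\cc$, and the blocks of $p$ from the $n$-th on do.

\subsection{Meeting and avoiding open sets}

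For a history $h$ of $p$ and $X\subseteq F_h$, let $w_h^*(X)$ be the least $k$ for which there are sets $Z_v$, one for each free leaf $v$ of $h$, such that $\nu_v(Z_v)\le k$ and
\[
w_h\{h'\in X: h'\text{ has no leaf in any }Z_v\}\le k .
\]
This is a norm, and $w^*_h\le w_h$. We extend it to higher levels as in \eqref{eq:compose}.

Suppose the block of $h$ has quality $\ge4k$, where $k\ge1$. Removing sets of norm $\le2k$ from sets of norm $\ge2k+2$ leaves a box. Therefore
\begin{equation}\label{eq:star}
w_h^*(F_h[G])>2k\quad\text{whenever }\nu_v(G_v)\ge2k+2\text{ for all free }v .
\end{equation}

\begin{lemma}\label{lem:avoid}
Suppose the $n$-th block of $p$ has quality $\Theta_n\ge4$ for every $n$. Let $V$ be a c.e.\ set of histories that contains the bad ones but not the stem. If $w_h^*(F_h\cap V)\le\Theta_n/4$ for all $n$ and all $h\in H_n\setminus V$, then $p$ has an extension none of whose trees passes through a member of $V$.
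\end{lemma}

\begin{proof}
Declare bad every history that extends a member of $V$. In the $n$-th block, with $k=\lfloor\Theta_n/4\rfloor$, lower each $\nu_v$ by $2k+1$, and replace each $w_h$ by $w_h^*$ lowered by $k$. By \eqref{eq:star} the new quality is at least $k$, so we obtain a condition.
\end{proof}

The next lemma says that an open set which cannot be avoided can be entered without losing control above the free leaves. We offer many consecutive opportunities to enter it. Steering the tree into a box will interfere with only a few of them.

\begin{lemma}\label{lem:phases}
Let $W\subseteq\TT$ be $\xi$-effectively open, and suppose that $W$ meets $[q]$ for every extension $q$ of $p$. Then, for almost all $n$, there is a refinement of $p$ at $n$ of quality $\ge\theta_n$ such that every tree of $[p]$ passing through it lies in $W$.
\end{lemma}

\begin{proof}
Let $K=2^{\theta_n}$ and $t=K+2$. By \eqref{eq:growth}, we may assume that all blocks from the $n$-th on have quality $\ge4t$. Let $V$ be the set of histories $h$ of $p$ such that $h$ is bad or every tree through $h$ is in $W$. It is c.e.\ in $\xi$ and closed under successors. For $m\geq n$, call $h\in H_m$ \emph{forced} if $w_h^*(V\cap H_{m'})>t$ for some $m'\ge m$. By \eqref{eq:star}, $w_h^*(F_h)>t$ for every history from level $l_n$ on, so this inequality persists when $m'$ increases.

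\emph{Step 1: every history from level $l_n$ on is forced.} Suppose not. If $h$ is not forced, its forced successors have $w^*_h$-norm $\le t$. In particular, there are unforced histories at all later levels.

The set of forced histories is c.e.\ in $\xi$. Apply (Q3) to it with $I_m=H_{m+1}$, obtaining sets $V_{m,j}$. For each $h\in H_m$ and $j\le m$, enumerate $V_{m,j}\cap F_h$, stopping just before its $w_h^*$-norm would exceed $t$. Let $V'$ be the c.e.\ set consisting of all histories enumerated in this way and all bad ones. For good $h\in H_m$ we have $w^*_h(F_h\cap V')\le t+m+1$. For large $m$, this is at most a quarter of the quality of the $m$-th block, and $V'$ contains all forced successors of every unforced $h\in H_m$.

Move the stem to an unforced history at a sufficiently high level, remove that history from $V'$, and apply Lemma~\ref{lem:avoid}. From the stem on, the trees of the resulting extension pass only through unforced histories of $p$. Hence they are not in $W$, a contradiction.

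Let $J=KD_{l_n}+1$. By Step 1 we can choose $n=n_0<n_1<\dots<n_J$ such that
\[
w^*_h(V\cap H_{n_{j+1}})>t\qquad\text{for all }j<J\text{ and }h\in H_{n_j}.
\]
Write $L_j$ for the set of nodes of level $l_{n_j}$. For $v\in L_0$ and $G\subseteq L_J$, say that $j<J$ is \emph{safe} for $G$ at $v$ if the set
\begin{equation}\label{eq:safe}
\bigl\{u\in L_j:\nu_u\{u'\in L_{j+1}:\nu_{u'}(G)=0\}\le t\bigr\}
\end{equation}
is non-null above $v$. Say that $G$ is \emph{stable} at $v$ if all but at most $K$ of the $j<J$ are safe. Stability is preserved by supersets, and a stable set is non-null above $v$.

\emph{Step 2: if $G_1,\dots,G_K$ cover the part of $L_J$ above $v$, then one of them is stable.} For $u\in L_j$ above $v$, let $A(u)=\{i:\nu_u(G_i)\ge1\}$. This set is nonempty, because the whole set above $u$ has norm $>K$. For $I\subseteq\{1,\dots,K\}$, let $N_j(I)$ be the set of $u\in L_j$ above $v$ with $A(u)\subseteq I$. If $u\in N_j(I)$, then the complement of $N_{j+1}(I)$ above $u$ is a union of at most $K$ null sets. So it has norm $\le K$.

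We define $I_0\supseteq I_1\supseteq\dots\supseteq I_J$, starting with $I_0=\{1,\dots,K\}$, so that
\begin{equation}\label{eq:inv}
\nu_v(N_j(I_j))\ge|I_j|+2 .
\end{equation}
If $j$ is safe for every $G_i$ with $i\in I_j$, let $I_{j+1}=I_j$. The set $N_{j+1}(I_j)$ has norm $\ge t$ above each member of $N_j(I_j)$, so \eqref{eq:inv} is preserved.

Otherwise, choose $i\in I_j$ such that $j$ is not safe for $G_i$, and let $I_{j+1}=I_j\setminus\{i\}$. For all $u\in N_j(I_j)$ outside a null set, $\{u'\in L_{j+1}:i\notin A(u')\}$ has norm $>t$ above $u$. It is covered by $N_{j+1}(I_{j+1})$ and a set of norm $\le K<t$. Hence $N_{j+1}(I_{j+1})$ has norm $\ge t$ above $u$. These $u$ form a set of norm $\ge|I_j|+1$, so \eqref{eq:inv} is again preserved.

Since $N_J(I_J)\ne\emptyset$, the set $I_J$ is nonempty. The second case occurs fewer than $K$ times, so $G_i$ is stable for every $i\in I_J$.

\emph{Step 3: the refinement.} It goes from $l_n$ to $l_{n_J}$. For a nonempty set $G$ above $v\in L_0$, let $\nu'_v(G)=\lceil\log_2k\rceil$, where $k$ is the least number of unstable sets that cover $G$. This is a norm whose null sets are the unstable sets. These include all the sets that are null in $p$. By Step 2, the whole set has norm $\ge\theta_n$. For $h\in H_n$, let $F'_h$ be the set of extensions of $h$ in $V\cap H_{n_J}$, with the norm $w_h$. It remains to show that $w_h(F'_h[G])\ge\theta_n$ for each $\nu'$-box $G$ for $h$.

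By the choice of $J$, some $j$ is safe for $G_v$ at $v$ for every free leaf $v$ of $h$. Let $G$ also denote the union of the sets $G_v$. In the rest of the proof, we only consider nodes above free leaves of $h$. We go from $h$ to level $l_{n_J}$ in three parts.

First, the sets \eqref{eq:safe} are non-null. So the histories $h_1\in H_{n_j}$ whose leaves lie in them form a set of $w_h$-norm $\ge4t$.

Second, fix such an $h_1$, and let $Z=\{u'\in L_{j+1}:\nu_{u'}(G)=0\}$. Call a node $u$ of level $l_m$, where $n_j\le m\le n_{j+1}$, \emph{dangerous} if $\nu_u(Z)>t$. No leaf of $h_1$ is dangerous. Above a node that is not dangerous, the dangerous nodes at the end of the next block have norm $\le t$. Let $X$ be the set of histories in $V\cap H_{n_{j+1}}$ with no leaf in $Z$. By downward induction on $m$, every $h'\in H_m$ extending $h_1$ that has no dangerous leaf and satisfies $w^*_{h'}(V\cap H_{n_{j+1}})>t$ also satisfies $w_{h'}(X)>t$. For the induction step, use the dangerous nodes as the sets $Z_v$ in the definition of $w^*$. In particular, $w_{h_1}(X)>t$.

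Third, if $h_2\in X$, then $G$ is non-null above each leaf of $h_2$. So the extensions of $h_2$ with leaves in $G$ have norm $\ge4t$, and they all lie in $V$. By \eqref{eq:compose}, $w_h(F_h'[G])>t\geq\theta_n$.
\end{proof}

We now bring in the second coordinate. A \emph{pair} $(p,R)$ consists of a condition and a piece. It determines the nonempty $\Pi^0_1$ class
\[
[p,R]=\{(T,B)\in Q\cap R:T\in[p]\}.
\]
A pair $(q,R')$ \emph{extends} $(p,R)$ if $q$ extends $p$ and $R'\subseteq R$.

\begin{lemma}\label{lem:fusion}
Let $\mathcal P(\bb,O)$ be a c.e.\ relation between blocks over $p$ and clopen sets $O\subseteq R$, which depends only on $\bb$ and $Q\cap O$. Suppose that, for any finitely many subpieces $R_j$ of $R$ and almost all $n$, there are a block $\bb$ at $n$ of quality $\ge\theta_n$ and subpieces $R'_j\subseteq R_j$ with $\mathcal P(\bb,\bigcup_jR'_j)$. Then, for infinitely many $n$, there is a block $\bb$ at $n$ of quality $\ge\theta_n$ with $\mathcal P(\bb,R)$.
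\end{lemma}

\begin{proof}
Given $n_0$, apply Lemma~\ref{lem:generic} to the family of all $O$ such that $\mathcal P(\bb,O)$ holds for some block $\bb$ at some $n\ge n_0$ of quality $\ge\theta_n$.
\end{proof}

The hypothesis of this lemma may be verified non-effectively. The blocks in its conclusion can nevertheless be found by a computable search.

\begin{lemma}\label{lem:cover}
Let $U\subseteq\TT\times\Cantor$ be effectively open, and suppose it meets $[q,R']$ for every extension $(q,R')$ of $(p,R)$. Then, for infinitely many $n$, there is a refinement of $p$ at $n$ of quality $\ge\theta_n$ such that $U$ contains every $(T,B)\in[p,R]$ with $T$ passing through it.
\end{lemma}

\begin{proof}
The required property is c.e., so we verify the hypothesis of Lemma~\ref{lem:fusion}. Given subpieces $R_j$, let $W_j$ be the projection of $Q\cap R_j\cap U$ to $\TT$. Each $W_j$ is $\xi$-effectively open and meets $[q]$ for every extension $q$ of $p$. By moving the stem repeatedly, we see that the same holds for $\bigcap_jW_j$. Apply Lemma~\ref{lem:phases} to this intersection, and then Lemma~\ref{lem:select}.
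\end{proof}

Unless we say otherwise, functionals are $\{0,1\}$-valued, with trees and their paths coded as binary sequences.

\begin{lemma}\label{lem:total}
Let $(p,R)$ be a pair and let $\Psi$ be a functional.
\begin{enumerate}
\item There is an extension $(q,R')$ such that either $\Psi$ is total on $[q,R']$, or $\Psi$ diverges on one fixed input throughout $[q,R']$.
\item If $\Psi$ is total on $[p,R]$, there is an extension $(q,R')$ such that either $\Psi(T,\cdot)$ is constant on $(Q\cap R')_T$ for all $T\in[q]$, or it is injective there for all $T\in[q]$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) If no extension gives divergence, then Lemma~\ref{lem:cover} applies to $\{(T,B):\Psi(T,B)(m){\downarrow}\}$ for every $m$. Search for successive refinements, one for each $m$, and insert them.

(2) Suppose that no extension gives the first alternative. We claim that, for every $k$ and every extension $(q,R')$, there is an extension $q'$ of $q$ such that $\Psi(T,\cdot)$ takes at least $2^k$ values on $(Q\cap R')_T$ for all $T\in[q']$. Indeed, it takes two values for some $T\in[q]$. After moving the stem, Lemma~\ref{lem:select} gives two subpieces whose fibers have disjoint images for all $T\in[q]$. Now apply the inductive hypothesis to each of them in turn.

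Fix $l$. Let $\mathcal P(\bb,O)$ say that $\bb$ is a refinement of $p$, and that $\Psi(T,B)\ne\Psi(T,B')$ whenever $T\in[p]$ passes through $\bb$, $B,B'\in(Q\cap O)_T$, and $B\res l\ne B'\res l$. This relation is c.e. Given subpieces $R_j$, first make them $l$-narrow. Let $W$ be the set of $T$ for which there are $B_j\in(Q\cap R_j)_T$ with the outputs $\Psi(T,B_j)$ pairwise incompatible. By the claim, $W$ meets $[q]$ for every extension $q$. So Lemmas~\ref{lem:phases} and~\ref{lem:select} verify the hypothesis of Lemma~\ref{lem:fusion}. Search for successive refinements with $\mathcal P(\bb,R)$, one for each $l$, and insert them. This gives the second alternative.
\end{proof}

\subsection{The paths that compute the tree}

Above a free leaf, we can prevent a given functional from computing $T$.

\begin{lemma}\label{lem:refute}
For every condition $p$ and every functional $\Phi$, there are an extension $q$ and a number $m$ with the following property. If $T\in[q]$ and $P$ is a path of $T$ through a free leaf of the stem of $p$, then $\Phi(P)$ does not correctly compute the first $m$ bits of $T$.
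\end{lemma}

\begin{proof}
Move the stem up by one block. It now contains the two immediate successors of each free leaf of the old stem. It suffices to deal with one such successor $\sigma$ at a time. Let $\sigma'$ be its sibling. All leaves above $\sigma$ or $\sigma'$ are free, in every extension.

Move the stem to a level $l_n$ so high that all remaining blocks have quality $\ge D_{l_n}+4$. Choose a leaf $v_0$ above $\sigma'$, and pairwise disjoint non-null sets $Y_i$, for $i\le D_{l_n}$, of nodes of level $l_{n+1}$ above $v_0$. Give a node $u$ the \emph{color} $i$ if, within $|u|$ steps, $\Phi(u)$ decides membership for all nodes of level $l_{n+1}$, and the nodes it accepts above $v_0$ form a nonempty subset of $Y_i$. A node has at most one color, and its extensions inherit it.

For each leaf $v$ of the stem above $\sigma$, select a color that is non-null above $v$ at some level $l_{n'}$, if there is one. Let $i$ be a color that was not selected. Call a node $u$ above $\sigma$, at one of the levels of the condition, \emph{dangerous} if the color $i$ is non-null above $u$ at some such level. This is a c.e.\ property, and it includes the case that $u$ itself has color $i$. A color that is non-null at one level is non-null at all later ones. Hence, above a node that is not dangerous, the dangerous nodes of each level form a null set.

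At a sufficiently high level, the non-dangerous nodes are non-null above each $v$. This is because either $v$ is not dangerous, or the nodes with the color selected for $v$ are non-null and not dangerous. So there is a good history with no dangerous leaf whose leaves above $v_0$ all extend members of $Y_i$. Move the stem there.

Let $V$ consist of the bad histories and those with a dangerous leaf. Then $w_h^*(F_h\cap V)=0$ for $h\notin V$, so Lemma~\ref{lem:avoid} applies. No tree $T$ in the resulting extension has a node of color $i$ above $\sigma$. But a path that correctly computed level $l_{n+1}$ of $T$ would have such a node.
\end{proof}

Conversely, we can make paths compute $T$ at the cost of binding their leaves. For $T\in[p]$, let $E_p(T)$ be the set of paths $P$ of $T$ such that, for every $n$, the leaf $P\res l_n$ is bound in the corresponding history of $T$. This set does not change when we pass to an extension.

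\begin{lemma}\label{lem:code}
Suppose that, for every $(T,B)\in[p,R]$, $\Gamma(T,B)$ is a path of $T$ through a free leaf of the stem. Then there are a pair $(q,R')$, with $[q]\subseteq[p]$ and $R'\subseteq R$, and a node $\sigma$ above a free leaf of the stem of $p$, such that:
\begin{enumerate}
\item On $[q,R']$, the path $\Gamma(T,B)$ extends $\sigma$ and uniformly computes $T$.
\item Every history of $q$ is a history of $p$. Its free leaves are the same, except that some leaves above $\sigma$ may become bound.
\item $E_q(T)=E_p(T)\cup\{\Gamma(T,B):B\in(Q\cap R')_T\}$ for all $T\in[q]$.
\end{enumerate}
\end{lemma}

\begin{proof}
Choose a point of $[p,R]$, and let $\sigma$ be the node of level $l_0+1$ on its image under $\Gamma$. By moving the stem and applying Lemma~\ref{lem:select}, we may assume that $\Gamma(T,B)$ extends $\sigma$ throughout $[p,R']$ for a subpiece $R'$. By moving the stem further, we may assume that for every $n$ and every node $v$ of level $l_n$ there are pairwise disjoint non-null sets $Y_{v,h}$, for $h\in H_n$, above $v$. Choose them computably.

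Let $N$ be the c.e.\ set of all $(g,u)$, with $g$ a history and $u$ a node, such that no $(T,B)\in[p,R']$ with $T$ through $g$ has $u\subset\Gamma(T,B)$. A leaf $v\supseteq\sigma$ of $h\in H_n$ remains free if some $(g,u)$ with $g\subseteq h$ and $u\subseteq v$ is enumerated into $N$ within $l_n$ steps. Otherwise it becomes bound. Restrict $F_h$ to the histories whose leaves above each newly bound $v$ lie in $Y_{v,h}$, and discard the histories that are no longer reached.

A box for the remaining free leaves, together with these sets $Y_{v,h}$, is a box in $p$. So the qualities do not decrease. Leaves above free leaves are still free, and so are the leaves above the sibling of $\sigma$. We have therefore defined a condition $q$ satisfying (2).

Statement (3) follows by compactness. Finally, let $P=\Gamma(T,B)$ with $(T,B)\in[q,R']$. Every leaf $v=P\res l_n$ is newly bound. Hence the history of $T$ of height $l_n$ is the unique $h$ with $P\res l_{n+1}\in Y_{v,h}$. This proves (1).
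\end{proof}

\subsection{Splitting}\label{sec:split}

The aim of this subsection is to show that Lemma~\ref{lem:code} is the only reason for which leaves ever need to be bound.

\begin{proposition}\label{prop:split}
Let $\Psi$ be total on $[p,R]$. There is an extension $(q,R')$ such that one of the following holds on $[q,R']$:
\begin{itemize}
\item[(a)] $\Psi$ is constant;
\item[(b)] $\Psi(T,B)$ uniformly computes a path of $T$ through a free leaf of the stem of $q$;
\item[(c)] $\Psi(T,B)$ uniformly computes $T$.
\end{itemize}
\end{proposition}

For the rest of this subsection, assume that no extension of $(p,R)$ satisfies (a) or (b). We work towards (c) by separating outputs one pair of situations at a time, much as in canonical Ramsey theory \cite{PV85}. Throughout, $(q,R')$ denotes an arbitrary extension of $(p,R)$. For a situation $s$ of a block over $q$ and a clopen set $O\subseteq R'$, define the \emph{image}
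\[
\Psi[s,O]=\{\Psi(T,B):(T,B)\in Q\cap O,\ T\in[q],\ T\text{ passes through a member of }F_s\}.
\]
Images are uniformly $\Pi^0_1$ classes. They can only shrink when the block is refined or $O$ is made smaller.

\begin{lemma}\label{lem:partition}
Let $\bb$ be a block over $q$ at $n$, and suppose that $\bb$ and the blocks of $q$ from the $n$-th on have quality $\ge2\Theta$, where $\Theta\geq1$. Let $s$ be a situation, $R_1$ a subpiece of $R'$, and $C\subseteq\Cantor$ a clopen set. Then there are a refinement of $\bb$ of quality $\ge\Theta$ and a subpiece $R_2\subseteq R_1$ for which $\Psi[s,R_2]$ is contained in $C$ or disjoint from $C$. Apart from prolonging $\bb$, the construction uses and changes only the data of $s$ and of its slots.
\end{lemma}

\begin{proof}
On $[q,R']$, whether $\Psi(T,B)\in C$ depends only on the first $l$ levels of $T$ and on $B\res l$, for some $l$. Let $R_2\subseteq R_1$ be $l$-narrow. After prolonging $\bb$, we can write $F_s=X_0\cup X_1$ so that the outputs on $[q,R_2]$ lie in $C$ above $X_0$ and outside $C$ above $X_1$.

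Suppose that $w_s(X_0\cap F_s[G])\ge\Theta$ for every box $G$ all of whose sets have norm $>\Theta$. Then replace $F_s$ by $X_0$, and lower the norms of the slots of $s$ by $\Theta$.

Otherwise, fix a box $G$ for which this fails. Replace $F_s$ by $X_1$, and replace the norm $\nu_x$ of each slot of $s$ by $\nu_x(\,\cdot\,\cap G_x)$. If $G'$ is a box inside $G$, then $F_s[G']$ has norm $\ge2\Theta$ and its part in $X_0$ has norm $<\Theta$. So its part in $X_1$ has norm $\ge\Theta$.

In both cases, the other situations acquire no new boxes.
\end{proof}

An \emph{option} for $(q,R')$ consists of a refinement of $q$ at $0$ and a subpiece of $R'$. Its quality is that of the refinement. Its image is the image of its only situation on that subpiece, which is nonempty if the quality is positive.

A \emph{splitting at $v$} consists of two options that end at the same level, have disjoint images, and have the same norm at every free leaf of the stem except possibly $v$. The splitting is \emph{hidden} if the norms agree at all the free leaves of the stem. Its quality is the smaller of the two qualities.

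\begin{lemma}\label{lem:oneleaf}
Let $D=D_{l_0}$, where $l_0$ is the height of the stem of $q$, and let $\Theta\geq1$. If $q$ has quality $\ge2^{D+3}\Theta$, then $(q,R')$ has a splitting of quality $\ge\Theta$ at some free leaf.
\end{lemma}

\begin{proof}
Let $\Theta_1=2^{D+1}\Theta$. We first show that there are two options of quality $\ge\Theta_1$ with disjoint images. Suppose not. Call a clopen set \emph{accepted} if it contains the image of an option of quality $\ge\Theta_1$. Any two accepted sets intersect. By two applications of Lemma~\ref{lem:partition}, one of the four cells determined by any two clopen sets is accepted. So the accepted sets form an ultrafilter, that is, they are the clopen neighborhoods of a point $y$. Acceptance is c.e.\ in $\xi$, so $y\leT\xi$.

Let $W$ be the set of $T$ such that $\Psi(T,B)$ is incompatible with $y$ for some $B\in(Q\cap R')_T$. It is $\xi$-effectively open. Since (a) fails, it meets $[q']$ for every extension $q'$ of $q$. Apply Lemma~\ref{lem:phases} at some $n$ with $\theta_n\ge\Theta_1$, insert the refinement, and prolong the first block to its end. Lemma~\ref{lem:select} now gives an option of quality $\ge\Theta_1$ whose image omits $y$. The image is closed, so some accepted set omits $y$, a contradiction.

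Take two options of quality $\ge\Theta_1$ with disjoint images, prolonged to end at the same level. Let $C$ be a clopen set separating the images, and let $v_1,\dots,v_k$ be the free leaves of the stem. Form a block with two slots at each $v_i$, carrying the norms of the first and of the second option, and with situations $s_0,\dots,s_k$. The situation $s_j$ uses the second slot at $v_i$ if $i\le j$, and the first slot otherwise. The situations $s_0$ and $s_k$, with their pieces, are the two options. The other situations take their sets of histories and norms $w$ from $q$, and have the piece $R'$.

This block has quality $\ge\Theta_1$. Apply Lemma~\ref{lem:partition} to $s_1,\dots,s_{k-1}$ in turn. Since $k\le D$, the quality remains $\ge\Theta$. For some $j$, the images of $s_{j-1}$ and $s_j$ now lie on opposite sides of $C$. These two situations give a splitting at $v_j$.
\end{proof}

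Let $g(N)=N\cdot2^{(N+4)(N^4+1)}$.

\begin{lemma}\label{lem:separate}
Let $\bb$ be a block over $q$ at $n$ whose sets $F_s$ are pairwise disjoint, and let $R_1,\dots,R_k$ be subpieces of $R'$. Let $N$ be at least $k$, $D_{l_n}$, and the number of situations. Suppose that $\bb$ and the blocks of $q$ from the $n$-th on have quality $\ge g(N)$. Then there are a refinement of $\bb$ of quality $\ge N$ and subpieces $R'_j\subseteq R_j$ with the following property. For all $s$ and $j$, there is a slot $x$ used by $s$ such that
\[
\Psi[s,R'_j]\cap\Psi[s',R'_{j'}]=\emptyset\qquad\text{for all }j'\text{ and all }s'\text{ that do not use }x .
\]
If, for every $\Theta$, every extension of $(p,R)$ of quality $\ge\Theta$ has a hidden splitting of quality $\geq\Theta$, then we can make these images disjoint whenever $s\ne s'$.
\end{lemma}

\begin{proof}
We refine the block and shrink the pieces in steps. Each step makes one more pair of images disjoint and divides our lower bound on the quality by $2^{N+4}$. There can be at most $N^4$ steps.

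Suppose the current bound is $2^{N+4}\Theta$. If $h_s$ is bad, the images of $s$ are empty. If it is good, then for each $j$ Lemma~\ref{lem:oneleaf} gives a splitting of $(q_s,R_j)$ of quality $\ge2\Theta$ at some free leaf. Let $x(s,j)$ be the slot that $s$ uses there. If these slots witness the conclusion, we stop.

Otherwise, there are $s,j,s',j'$ such that $s'$ does not use $x(s,j)$ and the two images meet. Lift each of the two options of the splitting. The two lifts agree on $s'$ and on all the slots it uses. Let $C$ be a clopen set separating the images of the two options. Apply Lemma~\ref{lem:partition} to $s'$, $R_{j'}$, and $C$, in the same way in both lifts. Then keep the lift whose option has its image on the other side of $C$. Finally, shrink $R_j$ to the piece of that option over the trees through $F_s$, and shrink $R_{j'}$ as in Lemma~\ref{lem:partition} over the trees through $F_{s'}$. These are disjoint clopen sets of trees. The two images are now disjoint, and the quality is at least $\Theta$.

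If the splittings are hidden, the same step works for any $s'\ne s$.
\end{proof}

The first part of this lemma makes the output reveal a node of $T$. If the nodes revealed at different times lie on one path, we are essentially in case (b). If they do not, the output sees two different parts of $T$. We can then send it a bit through a correlation between these parts, without changing the norm on either one.

\begin{lemma}\label{lem:hidden}
If $q$ has quality $\ge\Theta$, then $(q,R')$ has a hidden splitting of quality $\ge\Theta$.
\end{lemma}

\begin{proof}
\emph{Step 1: labels.} Fix a large $n$, and write $\theta=\theta_n$ and $D=D_{l_n}\le\theta$. Let $M=\mathbb F_2^{7\theta+6}$, with the usual inner product, and let $\rho=|M|/2^{\theta+1}$. We need the following fact.
\begin{equation}\label{eq:clique}
\parbox{0.82\textwidth}{Given $i<2$ and at most $D$ subsets of $M$ of size $\ge\rho$, we can choose one element from each so that any two of the choices have inner product $i$.}
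\end{equation}
This is the usual argument behind Lindsey's lemma. For nonempty $X\subseteq M$, Parseval's identity gives
\[
\sum_{m\in M}\Bigl(\sum_{m'\in X}(-1)^{m\cdot m'}\Bigr)^2=|M||X| .
\]
So, for all but at most $9|M|/|X|$ elements $m$, at least a third of the $m'\in X$ satisfy $m\cdot m'=i$. Choose the elements one at a time. At each step, avoid the exceptions for all the remaining sets, and then restrict those sets to the elements that have inner product $i$ with the new choice. All sets keep size $\ge\rho3^{-D}$. The number of exceptions at any step is at most $9D\cdot2^{\theta+1}3^D<\rho3^{-D}$. This proves \eqref{eq:clique}.

Let $N=\theta|M|^\theta$. By \eqref{eq:growth}, if $n$ is large then above every node $v$ of level $l_n$ we can compute pairwise disjoint sets $Y_{v,m}$, for $m\in M$, of $\nu_v$-norm $\ge g(N)$. Define a block $\bb_n$ over $q$ from $l_n$ to $l_{n+1}$ as follows. Its slots are the pairs $(v,m)$, with the norms $\nu_v(\,\cdot\,\cap Y_{v,m})$. Its situations are the pairs $(h,\mu)$, where $h\in H_n$ and $\mu$ maps the free leaves of $h$ to $M$. The situation $(h,\mu)$ uses the slots $(v,\mu(v))$. Its histories are the members of $F_h$ in the box $(Y_{v,\mu(v)})_v$, with the norm $w_h$.

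There are at most $N$ situations, and their sets of histories are pairwise disjoint. For large $n$, the quality of $\bb_n$ is at least $g(N)$.

\emph{Step 2: the output reveals a slot.} Let $\mathcal P(\bb,O)$ say that $\bb$ refines some $\bb_n$ and that $\bigcap_xI_x=\emptyset$, where $I_x$ is the union of the images $\Psi[s,O]$ over the situations $s$ that do not use the slot $x$. This relation is c.e. By Lemma~\ref{lem:separate}, it satisfies the hypothesis of Lemma~\ref{lem:fusion}: a point of $\Psi[s,R'_j]$ lies outside $I_x$ for the slot $x$ associated with $s$ and $j$.

We can therefore compute blocks $\cc_0,\cc_1,\dots$ over $q$, on successive non-overlapping intervals of levels, such that $\mathcal P(\cc_r,R')$ holds. We take $\cc_r$ to be a block at some $n$ with $\theta_n\ge\Theta$, of quality $\ge\theta_n$.

Given $y\in\Cantor$, search for a slot $x$ of $\cc_r$ with $y\notin I_x$, and call the first one found $(v_r(y),m_r(y))$. This is a total computable function of $r$ and $y$. If $(T,B)\in[q,R']$, $y=\Psi(T,B)$, and $T$ passes through the situation $s$ of $\cc_r$, then $s$ uses the slot $(v_r(y),m_r(y))$.

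\emph{Step 3: two extensions.} Call a node \emph{inner} if it extends a free leaf of the stem of $q$, and \emph{outer} otherwise. For $i<2$, a label $m$ is \emph{$i$-allowed} at $v$ if $v$ is inner or the first coordinate of $m$ is $i$. A situation $(h,\mu)$ has \emph{class $i$} if all its labels are $i$-allowed and $\mu(v)\cdot\mu(v')=i$ for all distinct free leaves $v,v'$.

We turn $\cc_r$ into a plain block $\cc_r^i$. The successors of $h$ are the histories of the situations $(h,\mu)$ of class $i$. The norm of a set of successors is the maximum of its norms in these situations. For $k\ge1$, let $\nu_v(G)\ge k$ iff at least $2^k\rho$ labels $m$ that are $i$-allowed at $v$ satisfy $\nu_{(v,m)}(G)\ge k$. These are norms, and $\cc_r^i$ is a refinement of $q$.

At least $2^\theta\rho$ labels are allowed at each node, so the whole set has $\nu_v$-norm $\ge\theta$. A box for $h$ provides, at each free leaf, at least $\rho$ allowed labels for which it is non-null. By \eqref{eq:clique}, it is a box for some situation of class $i$. Hence $\cc_r^i$ has quality $\ge\theta$.

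Insert the blocks $\cc_r^i$, for all $r$, into $q$, and call the result $q^i$. Both $q^0$ and $q^1$ have quality $\ge\Theta$, and they have the same norms at all inner nodes.

\emph{Step 4: signals.} Write $v_r,m_r$ for $v_r(y),m_r(y)$. We say that $y$ \emph{signals $i$ at $r$} if one of the following holds:
\begin{itemize}
\item $v_r$ is outer and the first coordinate of $m_r$ is $i$;
\item $v_r$ and $v_{r+1}$ are inner, and $v_{r+1}$ extends a member of $Y_{u,m}$ for some slot $(u,m)$ of $\cc_r$ with $u\ne v_r$ and $m_r\cdot m=i$.
\end{itemize}
Let $(T,B)\in[q,R']$ and $y=\Psi(T,B)$, and suppose that $T$ passes through $\cc_r^i$ and $\cc^i_{r+1}$. Let $(h,\mu)$ be its situation in $\cc_r$. By Step 2, $v_r$ is a free leaf of $h$, $\mu(v_r)=m_r$, and $v_{r+1}\in T$. If $v_{r+1}$ is inner, then it lies above a free leaf $u$ of $h$, and $Y_{u,\mu(u)}$ is the only set $Y_{u',m}$ containing one of its initial segments. It follows that $y$ does not signal $1-i$ at $r$.

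It also follows that, if $T\in[q^0]$ and $y$ never signals $0$, then all the $v_r$ are inner and $v_0\subset v_1\subset\cdots$. Their union is then a path of $T$ through a free leaf of the stem, computed uniformly from $y$.

Let $U$ be the effectively open set of all $(T,B)$ for which a finite part of $\Psi(T,B)$ signals $0$ at some $r$. Since (b) fails, $U$ meets the class of every extension of $(q^0,R')$. Apply Lemma~\ref{lem:cover} to obtain a refinement of $q^0$ of quality $\ge\Theta$, insert it, and call the result $\bar q$. By compactness there is $r_0$ such that every output on $[\bar q,R']$ signals $0$ at some $r\le r_0$. By compactness again, there is a level $l$ of $\bar q$, bey$\!$ond the end of $\cc_{r_0+1}$, such that the same holds for every $(T,B)\in[q,R']$ whose history of height $l$ belongs to $\bar q$.

Both of our options have the piece $R'$. The first is the first block of $\bar q$, prolonged to level $l$. The second is the first block of $q^1$, prolonged to level $l$, with its node norms replaced by those of the first option. This replacement creates no new boxes, because $\bar q$ was obtained by refining $q^0$, and $q^0$ and $q^1$ agree at inner nodes. So both options have quality $\ge\Theta$. Every point in the first image signals $0$ at some $r\le r_0$, and no point in the second image does. The two options form a hidden splitting.
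\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:split}]
Let $\mathcal P(\bb,O)$ say that $\bb$ is a refinement of $p$ whose images $\Psi[h,O]$ are pairwise disjoint. By Lemma~\ref{lem:hidden}, the second part of Lemma~\ref{lem:separate} is available. Applied to the $n$-th block of $p$ with $N=\theta_n$, it verifies the hypothesis of Lemma~\ref{lem:fusion}. Search for infinitely many successive refinements with $\mathcal P(\bb,R)$, and insert them.

On the resulting extension, $\Psi(T,B)$ computes the history of $T$ at the bottom of each inserted block: wait until all the images but one have been excluded. So (c) holds.
\end{proof}

\subsection{The construction}

We can now assemble the first main theorem. We repeat its statement.

\begin{restated}
There is a continuous map $S\mapsto A_S$ from trees on $\N$ to $\Cantor$ such that the degree $\dg a_S$ of $A_S$ has the following properties.
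\begin{enumerate}
\item $\dg a_S$ is minimal and hyperimmune-free.
\item There is a bijection $f\mapsto\dg b_f$ from $[S]$ onto the strong minimal covers of $\dg a_S$.
\item Every other degree $\dg b>\dg a_S$ equals $\dg a_S\vee\dg c$ for some $\dg c<\dg b$.
\item $A_S$ is arithmetical in $S$, and $f$ is arithmetical in $S\oplus Y$ for every $Y\in\dg b_f$.
\end{enumerate}
\end{restated}

\begin{proof}
List the functionals of one variable as $\Phi_e$ and those of two variables as $\Psi_e$. List $\N^{<\N}$ as $\tau_0,\tau_1,\dots$, with each string after its proper initial segments. We construct a sequence of conditions with decreasing classes, starting from $p_0$, together with pieces $R_\tau$ for $\tau\in S$.

At stage $k$, to \emph{treat} a functional $\Psi$ on a piece is to replace the current condition and that piece as follows. Apply Lemma~\ref{lem:total}(1), and stop if it gives divergence. Otherwise, apply Lemma~\ref{lem:total}(2) and Proposition~\ref{prop:split}, and stop in cases (a) and (c). In case (b), let $\Gamma(T,B)$ be the path computed from $\Psi(T,B)$. Apply Lemma~\ref{lem:total}(2) to $\Gamma$, then Lemma~\ref{lem:refute} to $\Phi_0,\dots,\Phi_k$, and finally Lemma~\ref{lem:code}. After the treatment, $\Psi$ is everywhere partial, or is constant, or uniformly computes $T$.

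Stage $k$ has three steps.
\begin{itemize}
\item[(i)] Move the stem to a height greater than $k$, and apply Lemma~\ref{lem:refute} to $\Phi_0,\dots,\Phi_k$.
\item[(ii)] Treat the functional $(T,B)\mapsto\Phi_k(T)$ on the whole space.
\item[(iii)] If $\tau=\tau_k$ belongs to $S$, choose a piece as follows. For the empty string, take the whole space. If $\tau$ is $\eta$ followed by $i$, take the $i$-th member of a fixed infinite sequence of pairwise disjoint subpieces of $R_\eta$. Make this piece $|\tau|$-narrow, treat $\Psi_{|\tau|}$ on it, and call the resulting piece $R_\tau$.
\end{itemize}
Let $T=A_S$ be the union of the stems. It belongs to the class of every condition in the construction.

We always choose objects with the least suitable indices. The first $k$ levels of $T$ then depend only on $S\cap\{\tau_0,\dots,\tau_k\}$, so the map is continuous. Being a condition, a piece, or an extension is an arithmetical property of indices. So is each conclusion that we use, since by compactness it reduces to inclusions between $\Pi^0_1$ classes and effectively open sets. Hence the whole construction is arithmetical in $S$.

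\emph{Hyperimmune-freeness.} Suppose that an $\N$-valued functional is total on $T$. Some $\Phi_k$ has the same domain of convergence. By step (ii), the functional is total on a $\Pi^0_1$ class containing $T$, so its values there have a computable bound. Thus $T$ has hyperimmune-free degree. By (F1), (Q1), and Corollary~\ref{cor:tt}, it follows that no member of $Q_T$ is $T$-computable.

\emph{The paths that compute $T$.} Each application of Lemma~\ref{lem:code} adds to $E_p(T)$ a $\Pi^0_1(T)$ class $\{\Gamma(T,B):B\in(Q\cap R')_T\}$, which we call a \emph{coding class}. If $\Gamma(T,\cdot)$ is constant, as it always is in step (ii), this class consists of one $T$-computable path. Otherwise, the class comes from step (iii) for some $\tau\in S$, and we denote it by $E_\tau$. In that case $\Gamma(T,\cdot)$ is injective on $(Q\cap R_\tau)_T$, so
\begin{equation}\label{eq:E}
\text{every }P\in E_\tau\text{ satisfies }T\oplus P\equiv_{\mathrm T}T\oplus B\text{ for some }B\in(Q\cap R_\tau)_T .
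\end{equation}
In particular, $E_\tau$ has no $T$-computable member. So every coding class is nowhere dense in the set of paths of $T$.

We claim that every path $P$ of $T$ that computes $T$ lies in a coding class. Suppose that $\Phi_e(P)=T$ and that $P$ lies in none. Then $P\notin E_p(T)$ for the condition $p$ at the start of stage $e$, so in $p$ all sufficiently high leaves on $P$ are free. From stage $e$ on, every node $\sigma$ supplied by Lemma~\ref{lem:code} lies above a leaf at which Lemma~\ref{lem:refute} has just been applied to $\Phi_e$. Hence $P$ extends no such $\sigma$, and the leaves on $P$ remain free. At some stage $k\ge e$, therefore, $P$ passes through a free leaf of the stem in step (i). This contradicts $\Phi_e(P)=T$, and the claim follows.

By the Baire category theorem, some path of $T$ does not compute $T$. So $T$ is not computable. By step (ii), every set computable from $T$ is computable or computes $T$. This proves (1).

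\emph{Paths of $S$ give strong minimal covers.} Let $f\in[S]$. By compactness and narrowness, $\bigcap_n(Q\cap R_{f\res n})_T$ has exactly one element $B_f$. Let $\dg b_f$ be the degree of $T\oplus B_f$, so that $\dg b_f>\dg a_S$.

Suppose that $C=\Psi_n(T,B_f)$ is total. We treated $\Psi_n$ when defining $R_{f\res n}$. If $\Psi_n(T,\cdot)$ is constant on $(Q\cap R_{f\res n})_T$, then $C\leT T$. Otherwise it is injective there, so that $B_f\leT T\oplus C$, and the treatment ensures that $T\leT C$. Hence $C\in\dg b_f$. This shows that $\dg b_f$ is a strong minimal cover of $\dg a_S$.

\emph{All other degrees are cupped.} Let $\dg b>\dg a_S$, and suppose there is no $\dg c<\dg b$ with $\dg a_S\vee\dg c=\dg b$. Then every path $P$ of $T$ with $T\oplus P\in\dg b$ computes $T$, and so lies in a coding class. We show that $\dg b=\dg b_f$ for exactly one $f\in[S]$.

First, $\dg b$ is hyperimmune-free. If it were not, it would compute a function dominated by no $T$-computable function. By (F2), there would be $Z$ with $T\oplus Z\in\dg b$ such that $P_T(Z)$ lies in no coding class, a contradiction. By (F1) and Corollary~\ref{cor:tt}, there is therefore at most one $B\in Q_T$ with $T\oplus B\in\dg b$.

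Next, the paths $P$ with $T\oplus P\in\dg b$ are dense among the paths of $T$, and none of them is $T$-computable. They cannot be covered by finitely many nowhere dense sets, so they meet $E_\tau$ for infinitely many $\tau\in S$. By \eqref{eq:E}, the element $B$ exists, and $(T,B)\in R_\tau$ for all these $\tau$. The pieces of incomparable strings are disjoint, so these strings lie on a single path $f\in[S]$. Hence $B=B_f$ and $\dg b=\dg b_f$. Different paths of $S$ give different elements $B_f$, so $f$ is unique.

A strong minimal cover of $\dg a_S$ is never of the form $\dg a_S\vee\dg c$ with $\dg c$ strictly below it. Thus we have proved (2) and (3).

Finally, let $Y\in\dg b_f$. The set $B_f$ is the unique $B\in Q_T$ with $T\oplus B\equiv_{\mathrm T}Y$, and in particular $B_f\leT Y$. The initial segments of $f$ are exactly the $\tau\in S$ with $(T,B_f)\in R_\tau$. Since the construction is arithmetical in $S$, this proves (4).
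\end{proof}

\begin{thebibliography}{99}

\bibitem{BL12}
G.~Barmpalias and A.~E.~M. Lewis, \emph{Measure and cupping in the Turing degrees}, Proc. Amer. Math. Soc. \textbf{140} (2012), 3607--3622.

\bibitem{CGM16}
M.~Cai, N.~Greenberg, and M.~McInerney, \emph{DNR and incomparable Turing degrees}, Forum Math. Sigma \textbf{4} (2016); arXiv:1504.02805.

\bibitem{DJS96}
R.~Downey, C.~G. Jockusch, Jr., and M.~Stob, \emph{Array nonrecursive degrees and genericity}, in: Computability, Enumerability, Unsolvability, London Math. Soc. Lecture Note Ser. 224, Cambridge Univ. Press, 1996, 93--104.

\bibitem{FNS08}
S.~Figueira, A.~Nies, and F.~Stephan, \emph{Lowness properties and approximations of the jump}, Ann. Pure Appl. Logic \textbf{152} (2008), 51--66.

\bibitem{Ish99}
S.~Ishmukhametov, \emph{Weak recursive degrees and a problem of Spector}, in: Recursion Theory and Complexity (Kazan, 1997), de Gruyter, 1999.

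\bibitem{Joc69}
C.~G. Jockusch, Jr., \emph{Relationships between reducibilities}, Trans. Amer. Math. Soc. \textbf{142} (1969), 229--237.

\bibitem{JS72}
C.~G. Jockusch, Jr. and R.~I. Soare, \emph{$\Pi^0_1$ classes and degrees of theories}, Trans. Amer. Math. Soc. \textbf{173} (1972), 33--56.

\bibitem{Kec95}
A.~S. Kechris, \emph{Classical Descriptive Set Theory}, Graduate Texts in Mathematics 156, Springer, 1995.

\bibitem{KM17}
M.~Khan and J.~S. Miller, \emph{Forcing with bushy trees}, Bull. Symb. Log. \textbf{23} (2017), 160--180; arXiv:1503.08870.

\bibitem{KL09}
M.~Kumabe and A.~E.~M. Lewis, \emph{A fixed-point-free minimal degree}, J. Lond. Math. Soc. (2) \textbf{80} (2009), 785--797.

\bibitem{Kur83}
S.~A. Kurtz, \emph{Notions of weak genericity}, J. Symbolic Logic \textbf{48} (1983), 764--770.

\bibitem{LMPSV}
S.~Lempp, J.~S. Miller, A.~Pauly, M.~I. Soskova, and M.~Valenti, \emph{Minimal covers in the Weihrauch degrees}, arXiv:2311.12676.

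\bibitem{Lew07}
A.~E.~M. Lewis, \emph{$\Pi^0_1$ classes, strong minimal covers and hyperimmune-free degrees}, Bull. Lond. Math. Soc. \textbf{39} (2007); arXiv:0711.0287.

\bibitem{MPE70}
D.~A. Martin and M.~B. Pour-El, \emph{Axiomatizable theories with few axiomatizable extensions}, J. Symbolic Logic \textbf{35} (1970), 205--209.

\bibitem{PV85}
H.~J. Pr\"omel and B.~Voigt, \emph{Canonical forms of Borel-measurable mappings $\Delta\colon[\omega]^\omega\to\mathbb R$}, J. Combin. Theory Ser. A \textbf{40} (1985), 409--417.

\bibitem{RS99}
A.~Ros{\l}anowski and S.~Shelah, \emph{Norms on possibilities I: forcing with trees and creatures}, Mem. Amer. Math. Soc. \textbf{141} (1999), no.~671.

\bibitem{Spe56}
C.~Spector, \emph{On degrees of recursive unsolvability}, Ann. of Math. (2) \textbf{64} (1956), 581--592.

\end{thebibliography}

\end{document}
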